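\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\cyl}{\mathrm{cyl}}
\newcommand{\fan}{\mathrm{fan}}
\newcommand{\rim}{\mathrm{rim}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\title{The d-cone is not the ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}

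\begin{document}

\begin{abstract}
A thin elastic sheet that is pushed into a hollow cylinder is usually described as a developable cone whose profile solves a one-dimensional obstacle problem. For a sheet of thickness $h$, this predicts a minimal energy $E\,h^2|\log h|$, where $E$ is the minimum of the one-dimensional problem. We prove that this prediction fails at leading order: for every small indentation, there are admissible deformations with a strictly smaller prefactor. They carry a hierarchy of small additional vertices near one of the two rays along which the cone leaves the rim. We also show that for a sheet clamped to a cone along its boundary, the energy of the cone can exceed the minimum by an arbitrarily large factor. This disproves a conjecture formulated by Conti and Dondl.
\end{abstract}
\maketitle

\section{Introduction}

When a thin elastic sheet is confined, its energy concentrates along ridges and at vertices, see the review \cite{Wi}. The standard way to isolate a single vertex is to lay the sheet on a hollow cylinder and to press down its center. The resulting shape is known as the d-cone \cite{CM98,CM05}. We study this experiment for the energy
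\begin{equation}\label{eq:I}
I_h(y)=\int_{B_R}|Dy^TDy-\id|^2+h^2|D^2y|^2\dd x,\qquad y\in W^{2,2}(B_R;\R^3),
\end{equation}
where $h$ is the thickness of the sheet.

Since the work of Cerda and Mahadevan \cite{CM98,CM05}, the sheet has been modeled as a cone $y_\gamma(r,t)=r\gamma(t)$ over a closed unit speed curve $\gamma$ on the sphere. After its tip has been smoothed, such a cone has energy $\E(\gamma)h^2|\log h|+O(h^2)$, where $\E(\gamma)$ is the integral of the squared geodesic curvature. One is left with an obstacle problem for $\gamma$. Olbermann \cite{Ol} derived its small deflection limit and found necessary conditions for the minimizers of that limit. Figalli and Mooney \cite{FM} proved that for small indentations, the minimizers have exactly one fold.

The reduction from sheets to curves has been justified under boundary conditions that keep every ray from the center taut. In \cite{BKN,MO} these are $y(0)=0$ and $y=\gamma$ on $\partial B_1$, and in \cite{FM} they are $y(0)=0$ and $|y|=1$ on $\partial B_1$. The cylinder enforces no such condition, and the problem without it has remained open, see \cite[Section 5.1]{Mu}. Recently, Conti and Dondl \cite{CD} proved a lower bound of order $h^2|\log h|$ for sheets that are clamped to $y_\gamma$ on the boundary and free at the center. They state the conjecture that the sharp prefactor in that problem is $\E(\gamma)$.

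Here we show that the reduction fails in both problems once the rays are allowed to slacken. For the sheet in the cylinder, the reason is the concentrated force that the rim exerts at the points where the cone takes off, cf.~\cite{CM05,Wi}. If $\gamma$ may penetrate the obstacle by an amount of order $\ell^3$ on an arc of length $\ell$ around such a point, then $\E(\gamma)$ drops by an amount of order $\ell^3$. We show that the corresponding sector of the sheet can be lifted back above the rim by additional vertices, and that these contribute only $o(\ell^3)$ to the prefactor. We do not determine the optimal prefactor. The gain we obtain is small and requires extremely thin sheets, so there is no conflict with the success of the one-dimensional model in experiments.

Our competitors are obtained by smoothing piecewise affine isometries, as in Conti and Maggi \cite{CoMa}. We smooth each vertex at a cost of order $h^2|\log h|$, by surrounding it with a ring of smaller vertices. This displaces the ends of the ridges, so the lower bounds of order $h^{5/3}$ for a ridge with Dirichlet data \cite{Ve,CoMa} do not apply. We borrow three further ideas. The first is Brehm's extension argument for piecewise isometries \cite{Br}. The second is the dyadic refinement of folds towards an interface, familiar from compressed films \cite{BCDM,JS}. The third is the passage between isometric surfaces and their sum and difference, which is classical in the theory of bendings \cite{Po}.

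The paper is organized as follows. In Section \ref{sec:model} we state the two theorems and describe the take-off point. In Section \ref{sec:null} we show how to fill polygons by piecewise affine isometries, and in Section \ref{sec:patterns} we introduce the finitely many polygons that we need. Section \ref{sec:smooth} contains the smoothing of vertices and the proof for the clamped problem. The competitor for the sheet in the cylinder is constructed in Section \ref{sec:main}.

\medskip
\noindent{\bf Notation.} $B_r$ is the disc of radius $r$ around $0\in\R^2$, $S^1=\R/2\pi\Z$, $x^\perp=(-x_2,x_1)$ and $s_+=\max(s,0)$. At a jump of a function $f$, we write $[f]$ for the jump and $\bar f$ for the mean of the two one-sided limits. Constants $C$ may change from line to line.

\section{The indentation problem and its one-dimensional reduction}
\label{sec:model}

Let $\delta\in(0,1)$ be the indentation and let $R\geq1$. As in \cite{FM}, the obstacle is
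\[
O_\delta=\{z\in\R^3:\ z_1^2+z_2^2>1-\delta^2,\ z_3<\delta\}.
\]
The admissible deformations are
\[
\mathcal Y_\delta=\{y\in W^{2,2}(B_R;\R^3):\ y(0)=0,\ y(B_R)\cap O_\delta=\emptyset,\ y_3\geq\delta\text{ on }\partial B_R\}.
\]
The last condition prevents the sheet from rolling up and falling into the cylinder. For a unit speed curve $\gamma\in W^{2,2}(S^1;S^2)$ with geodesic curvature $\kappa$, we set
\[
\E(\gamma)=\int_{S^1}|\gamma''+\gamma|^2\dd t=\int_{S^1}\kappa^2\dd t,\qquad E_\delta=\min\{\E(\gamma):\gamma_3\geq\delta\}.
\]
The cone $y_\gamma$ satisfies the constraints if and only if $\gamma_3\geq\delta$. Multiplying it by a cutoff function on $B_h$ gives a deformation with energy at most $h^2(\E(\gamma)|\log h|+C)$.

\begin{theorem}\label{thm:main}
There is $\delta_*>0$ such that for all $\delta\in(0,\delta_*)$ and $R\geq 1$,
\[
\limsup_{h\to0}\ \frac{\inf_{\mathcal Y_\delta}I_h}{h^2|\log h|}<E_\delta .
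\]
More precisely, let $\gamma$ be a minimizer of the one-dimensional problem and let $\e>0$. Then there are $y_h\in\mathcal Y_\delta$ with $|Dy_h-Dy_\gamma|\leq\e$ on $B_R\setminus B_h$ and $\limsup_{h\to0}I_h(y_h)/(h^2|\log h|)<E_\delta$.
\end{theorem}

\begin{theorem}\label{thm:clamped}
Let $R=1$. There is a constant $C$ with the following property. For every $K>0$ there are a unit speed curve $\gamma\in C^2(S^1;S^2)$ with $\E(\gamma)\geq K$ and deformations $y_h\in W^{2,2}(B_1;\R^3)$ with $y_h=y_\gamma$ near $\partial B_1$, such that
\[
\limsup_{h\to0}\frac{I_h(y_h)}{h^2|\log h|}\leq C .
\]
\end{theorem}

The membrane term used in \cite{FM,CD} is the squared distance of $Dy$ from the linear isometries. It is bounded by the one in \eqref{eq:I}, so both theorems hold for that energy as well.

We need the following facts from \cite[Theorem 1.3 and Lemma 3.1]{FM}, which determine $\delta_*$. For small $\delta$, a minimizer $\gamma$ belongs to $C^{2,1}$, and $\{\gamma_3>\delta\}$ is a single interval whose complement has non-empty interior. Moreover, with the orientation for which $\kappa>0$ on the contact set, there is $\Lambda\in\R$ such that
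\begin{equation}\label{eq:EL}
\kappa''+\tfrac12\kappa^3+\Lambda\kappa\geq0,\qquad\text{with equality on }\{\gamma_3>\delta\}.
\end{equation}
On the contact set, $\kappa=\kappa_0:=\delta/\sqrt{1-\delta^2}$. We choose the parameter so that $\gamma$ leaves the rim at $t=0$.

\begin{lemma}\label{lem:force}
We have $m:=\kappa'(0+)>0$.
\end{lemma}
\begin{proof}
We cannot have $\kappa<\kappa_0$ on an interval $(0,t_0)$, since $\gamma$ would enter the obstacle. Hence $m\geq0$. Suppose that $m=0$. By \eqref{eq:EL} on the contact set, $\mu_0:=\frac12\kappa_0^3+\Lambda\kappa_0\geq0$, and by the equation for $t>0$, $\kappa''(0+)=-\mu_0$. Thus $\mu_0=0$. Uniqueness for the equation now gives $\kappa=\kappa_0$ for small $t>0$, so $\gamma$ does not leave the rim. This is a contradiction.
\end{proof}

\section{Null sheets and origami}
\label{sec:null}

All constructions are carried out in the variables of the F\"oppl--von K\'arm\'an model. On $\V=\R^2\times\R^2\times\R$, with points $X=(x,u,w)$, we consider the form
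\[
\langle X,X'\rangle=x\cdot u'+x'\cdot u+ww',\qquad Q(X)=\langle X,X\rangle=2x\cdot u+w^2 .
\]
It has three positive and two negative directions, and $Q(X)\geq0$ if $x=0$. We call $x$ the \emph{projection} of $X$. A segment or an affine plane is \emph{null} if $Q$ vanishes on differences of its points. A triangle with null sides lies in a null plane.

A \emph{sheet} over $U\subset\R^2$ is a locally Lipschitz map $X(x)=(x,u(x),w(x))$, which we identify with its image. We set
\[
\mathrm e(X)=Du+Du^T+Dw\otimes Dw,\qquad \F_h(X;U)=\int_U h^{-2}|\mathrm e(X)|^2+|D^2X|^2\dd x,
\]
and call the sheet \emph{null} if $\mathrm e(X)=0$. Note that $\F_h$ also controls $D^2u$. The passage to \eqref{eq:I} involves no approximation.

\begin{lemma}\label{lem:transfer}
Let $X$ be a sheet over a convex open set, with $|Du|,|Dw|\leq1$. Then $\xi(x)=x-\frac12u(x)$ is bi-Lipschitz. Define $y$ by $y\circ\xi=(x+\frac12u,w)$. The energy \eqref{eq:I} of $y$ on $\xi(U)$ is at most $Ch^2\F_h(X;U)$ for every open subset $U$, with a universal constant $C$. If $X$ is null, then $y$ is an isometric immersion.
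\end{lemma}
\begin{proof}
We have $|x+\frac12u|^2+w^2-|x-\frac12u|^2=Q(X)$. Therefore $(Dy^TDy-\id)\circ\xi=D\xi^{-T}\mathrm e(X)D\xi^{-1}$. The chain rule gives $|D^2y|\circ\xi\leq C|D^2X|$.
\end{proof}

If $\psi$ is Lipschitz and $\upsilon(s)=-\frac12\int_0^s\psi'^2$, then
\begin{equation}\label{eq:cone}
X(x)=x_1\Big((1,s),\ \big(-s\upsilon-\tfrac12\psi^2,\ \upsilon\big),\ \psi\Big),\qquad s=x_2/x_1,
\end{equation}
is a null cone over $\{x_1>0\}$, because $Q(X)=Q(\partial_2X)=0$.

A \emph{symmetry} $T$ is the composition of a translation of $\V$ with a map
\[
(x,u,w)\mapsto\Big(Ax,\ \alpha^2A^{-T}u-\alpha wp-\tfrac12(p\cdot Ax)p+\omega(Ax)^\perp,\ \alpha w+p\cdot Ax\Big),
\]
where $A\in GL(2)$, $\alpha\neq0$, $p\in\R^2$ and $\omega\in\R$. The symmetries form a group. They multiply $Q$ by $\alpha^2$ and map null sheets to null sheets. If $A=\id$, $\alpha=1$ and $\omega=0$, we speak of the \emph{tilt} by $p$. Using operator norms, we define the \emph{amplitude} and the \emph{weight} of $T$ by
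\[
a(T)=|\alpha||A^{-1}|,\qquad W(T)=a(T)^2|A||A^{-1}| .
\]
If $a(T)\leq1$ and $|A|\leq1$, the chain rule gives
\begin{equation}\label{eq:scaling}
\F_h(TX)\leq C\,W(T)\F_h(X),\qquad \|D(TX)-D(TX')\|_\infty\leq C\,a(T)\|DX-DX'\|_\infty,
\end{equation}
where $C$ depends only on a bound for $|p|$.

An \emph{origami} is a null sheet that is affine on each piece of a locally finite polygonal decomposition. A null plane that is a graph over $\R^2$ is determined by $Dw$ and by one of its lines. Hence $DX$ jumps only where $Dw$ does. A \emph{vertex} is a point where at least three jump segments meet. The vertices divide the jump set into straight \emph{creases}.

\begin{lemma}\label{lem:chords}
Let $X$ be an origami over a convex open set.
\begin{itemize}
\item[(i)] $Q(X(x)-X(x'))\leq0$ for all $x,x'$. In case of equality, the segment from $X(x)$ to $X(x')$ is contained in $X$.
\item[(ii)] At each vertex, $w$ minus a suitable affine function has a strict local extremum.
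\end{itemize}
\end{lemma}
\begin{proof}
(i) Parametrize $[x,x']$ affinely by $[0,1]$. Then $2(x'-x)\cdot\dot u=-\dot w^2$, so that
\begin{equation}\label{eq:chord}
Q(X(x)-X(x'))=\Big(\int_0^1\dot w\Big)^2-\int_0^1\dot w^2\leq0 .
\end{equation}
Assume equality, and let $Z=(z,u_Z,w_Z)$ lie on the null segment. For each $x''$, the function $Q(\cdot-X(x''))$ is affine on that segment, so $Q(Z-X(x''))\leq0$. Taking $x''=z$ gives $w(z)=w_Z$. Letting $x''\to z$ from all directions gives $u(z)=u_Z$.

(ii) We may assume that $X$ is a cone with apex $0$. By (i), $\langle X(e),X(e')\rangle\geq0$ for all unit vectors $e,e'$. Suppose that $\sum_j\theta_j(e_j,w(e_j))=0$ with $\theta_j>0$. Then $\sum_j\theta_jX(e_j)=(0,u_0,0)$, and $u_0\cdot e\geq0$ for all $e$. Hence $u_0=0$, and $\langle X(e_1),X(e)\rangle=0$ for all $e$. By (i), all creases lie on the line $\R e_1$, which is impossible at a vertex. So $0$ is not in the convex hull of the points $(e,w(e))$, and the claim follows by separation.
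\end{proof}

In particular, no vertex lies in the interior of a segment contained in $X$.

A \emph{null polygon} is a closed polygon $(X_1,\dots,X_n)$ in $\V$ with null sides, $n\geq4$. It is \emph{strict} if its projection is a simple polygon, possibly with straight angles, and $Q(X_i-X_j)<0$ for all non-adjacent corners. Strictness is an open condition among null polygons. A \emph{filling} is an origami with finitely many faces, defined over the projected polygon, that has the given boundary.

\begin{lemma}\label{lem:fill}
Let $\Pi$ be a strict null polygon with an even number of corners, and let $K>0$. Then all null polygons close to $\Pi$ have fillings with the following properties. The graph formed by the creases and the sides has a fixed combinatorial type, and its nodes depend continuously on the polygon. Creases meet the boundary only at corners, and each corner is the end of a crease. On each side, the inner normal derivative of $w$ exceeds $K$.
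\end{lemma}
\begin{proof}
\emph{Step 1: Quadrilaterals.} Consider a strict null quadrilateral. After a translation, its corners are $X_{1,3}=Z\pm E$ and $X_{2,4}=-Z\pm F$, with $Q(E)=-e^2<0$ and $Q(F)=-f^2<0$. Since the sides are null, $E,F,Z$ are mutually orthogonal and $4Q(Z)=e^2+f^2$. Call $O$ a \emph{center} if $Q(O-X_i)=0$ for all $i$. The centers are the points of the Euclidean $3$-space $\{E,F\}^\perp$ at distance $e$ from $Z$ and at distance $f$ from $-Z$. They form a circle, which depends continuously on the quadrilateral.

The null planes through a given side also form a circle. Exactly one of them is not a graph, and the others are parametrized by the normal derivative of $w$. Each such plane contains at most one center, since $Q>0$ on differences of centers. So the continuous map from centers to planes is injective, and hence bijective. Thus for all but at most four centers, the triangles $OX_iX_{i+1}$ have non-degenerate projections.

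Take such a center, and let $E_i=X_i-O$. Then $\langle E_1,E_3\rangle>0$. Choose $\theta,\theta'$ such that $E_1-\theta E_3-\theta'E_2$ has projection $0$. On this vector $0\leq Q=-2\theta\langle E_1,E_3\rangle$, so $\theta<0$. Hence adjacent triangles lie on opposite sides of their common edge, and they are not coplanar. The four triangles therefore form a filling with four creases.

\emph{Step 2: Flips.} Let $X_i$ be a corner of a strict null polygon and let $E_\pm=X_{i\pm1}-X_i$. Then $\langle E_-,E_+\rangle>0$. The points $X'$ with $Q(X'-X_{i\pm1})=0$ form a non-degenerate quadric $\mathcal Q$ in the hyperplane that bisects $X_{i-1}$ and $X_{i+1}$. Its tangent space $\{E_-,E_+\}^\perp$ at $X_i$ contains a vector $F$ with $Q(F)<0$. If $F-\theta_-E_--\theta_+E_+$ has projection $0$, then $0\leq Q(F)+2\theta_-\theta_+\langle E_-,E_+\rangle$, so $\theta_-\theta_+>0$. Hence one of $\pm F$ moves both projected sides into the polygon. Moving $X_i$ slightly along $\mathcal Q$ in this direction splits the polygon into a strict quadrilateral $X_{i-1}X_iX_{i+1}X_i'$ and a strict polygon in which $X_i'$ replaces $X_i$. We call this a \emph{flip}. The point $X_i'$ can vary in an open subset of $\mathcal Q$. It can therefore avoid any finite set of affine hyperplanes through $X_{i-1}$ or $X_{i+1}$.

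\emph{Step 3: Every strict null polygon is a limit of polygons that have a filling.} We adapt the argument of \cite{Br}. The function $w_0=\big|x_2-|x_1|\big|+x_2/2$ is positive away from $0$. It is the last component of an origami cone, because this property is preserved by tilts, by sign changes and by taking absolute values. Translate this cone far down in the $w$-direction. Then $Q(X(x)-Z)\to-\infty$ as $|x|\to\infty$, for all $Z$ near the given polygon.

We successively choose $Z_i=(z_i,u_i,w_i)$ near $X_i$, and modify $X$ on a bounded set so that it contains $Z_1,\dots,Z_i$. Number the corners so that the projected angle at $X_n$ is not straight. Choose $(z_i,w_i)$ outside the finitely many planes that contain a face of the current graph of $w$. Then choose $u_i$ such that $Z_{i-1}Z_i$ is null if $i>1$, and $Z_nZ_1$ is null if $i=n$. These are at most two independent linear equations. The function $q(x)=Q(X(x)-Z_i)$ is affine on each face, and $q(z_i)>0$. Along every ray $x=z_i+te$, we have
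\[
\frac{\mathrm d}{\mathrm dt}\,\frac qt=-\Big(\dot w-\frac{w-w_i}t\Big)^2<0 .
\]
So $\{q>0\}$ is a bounded polygon whose boundary meets each ray from $z_i$ exactly once. Over this polygon we replace $X$ by the cone with apex $Z_i$ and the same boundary. The new faces are null. The points $Z_j$ with $j<i$ are kept, since $Q(Z_j-Z_i)\leq0$. By Lemma \ref{lem:chords}(i), the final origami contains the sides $Z_iZ_{i+1}$.

\emph{Step 4: A flexible collar.} In $\Pi$, flip all odd corners $X_i$ to $X_i'$, then all even corners $X_j$ to $X_j'$, and then all odd corners once more, to $X_i''$. By the end of Step 2, we can arrange that for each odd $i$ the four vectors $X_{i\pm1}-X_i'$ and $X_{i\pm1}'-X_i'$ are linearly independent. Let $\Pi'$ be the resulting inner polygon. If $\Pi$ and $\Pi'$ are replaced by nearby null polygons, the implicit function theorem moves the points $X_i'$ continuously so that all quadrilaterals remain null. We use this to replace $\Pi'$ by a polygon that has a filling. From now on $\Pi'$ and its filling are fixed, and only $\Pi$ varies.

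Next we flip $X_{i+1}$ inside each quadrilateral $X_{i-1}X_iX_{i+1}X_i'$ of the first round. The new point can also be chosen to depend continuously on $\Pi$. Now each quadrilateral has at most one side on $\Pi$. We fill the quadrilaterals one after another by Step 1. The condition on the normal derivative leaves a non-empty open set of centers. Excluding finitely many of them, we make all interior sides of quadrilaterals into creases. These properties persist when $\Pi$ is perturbed.
\end{proof}

We will also use a simple consequence of the implicit function theorem. If a polygonal null path has two non-parallel sides, then any two points close to its endpoints are joined by a nearby null path.

\section{The model patterns}
\label{sec:patterns}

\subsection*{The grid}
For a constant $\mu>0$, consider the sheets
\[
X^*_\pm(x)=\Big(x,\ \big(-\mu x_1^3,\ -\tfrac16x_2^3\big),\ \pm\tfrac12x_2^2\Big),\qquad x_1>0 .
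\]
They are null parabolic cylinders to which a compression along the rulings has been added. They are invariant under $(x,u,w)\mapsto(2x,8u,4w)$, and under symmetries that translate or reflect $x_2$. The \emph{nodes} are the points of $X^*_\pm$ over $2^{-k}(1,j)$, $j,k\in\Z$. We join them by two kinds of null paths.

A path with constant $x_1,u_1$ and with $x_2=s$, $w=\psi(s)$ is null if and only if $u_2'=-\frac12\psi'^2$. If it starts on $X_\pm^*$, it ends on $X^*_\pm$ provided that $\psi'$ has the same mean and variance as $\pm s$. On an interval of length $l$, this variance is $l^2/12$. The \emph{arch} is the path for which $\psi'$ minus its mean takes the values $l,\frac l4,-\frac l4,-l$ on consecutive intervals of lengths $\frac l{90},\frac{44l}{90},\frac{44l}{90},\frac l{90}$. For the sign $+$ we also use the \emph{V-path}, for which these values are $-l/\sqrt{12}$ and $l/\sqrt{12}$ on the two halves. In all cases, the first and the last side lie strictly above the tangents to $\pm s^2/2$ at the respective endpoints. We join neighboring nodes in each row $x_1=2^{-k}$ by arches.

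Let $b^2=7\mu/2$. The \emph{zigzag} over $[\frac12,1]\times\{0\}$ is the null path on which $u_2=0$, $u_1$ is affine, and $w\geq0$ consists of $\nu$ equal teeth with slopes $\pm b$. It joins two nodes. We transport it by the symmetries above to all segments $[2^{-k-1},2^{-k}]\times\{2^{-k}j\}$.

The arches and zigzags form the \emph{grid}. All its cells are images under symmetries of the cell $\Pi_\pm$ over $[\frac12,1]\times[0,1]$, which consists of two zigzags, one long arch and two short arches. Let $\Pi_0$ be $\Pi_+$ with one short arch replaced by the V-path.

\begin{lemma}\label{lem:grid}
For suitable $\mu$ and $\nu$, the polygons $\Pi_+,\Pi_-,\Pi_0$ are strict.
\end{lemma}
\begin{proof}
On all corners, $u_1+\frac12b^2x_1$ has the same value. So on the difference of two corners, $Q=-b^2(\Delta x_1)^2+Q_2$, where $Q_2=2\Delta x_2\Delta u_2+(\Delta w)^2$. For non-adjacent corners over the same side of the rectangle, $Q<0$ by \eqref{eq:chord}. For a corner with $x_1=\frac12$ and one with $x_1=1$, $Q<0$ if $b$ is large. Fix such a $b$ and let $\nu\to\infty$, so that the height of the teeth tends to zero. For corners on different zigzags, $Q_2\to-\frac1{12}$.

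By symmetry, one case is left. One corner lies on the zigzag over $x_2=0$, at height $g$. The other is a corner $Y$ over one of the sides $x_1=\frac12$, $x_1=1$, and it is different from the endpoint $Y_0$ of that side over $x_2=0$. Finally $\tau=|\Delta x_1|>0$. Then $0\leq g\leq b\tau$ and
\[
Q=(g^2-b^2\tau^2)+Q(Y-Y_0)-2g\,w(Y).
\]
If $Y$ is not adjacent to $Y_0$, then $Q(Y-Y_0)<0$, and $Q<0$ for large $\nu$. If it is adjacent, then $Q(Y-Y_0)=0$ and $w(Y)>0$, and again $Q<0$.
\end{proof}

From now on $\mu$ and $\nu$ are fixed. The \emph{mirrored grid} is the image of the grid under $(x_1,u_1)\mapsto(-x_1,-u_1)$.

\subsection*{The chain}
The second pattern produces a slope of order $n$ from only $n$ cells of unit amplitude. Let $c>0$ be small and $q=2c^2$. Let $G$ be the tilt by $(0,c)$, and let $S=\frac12G$. With $2\rho^2=q+q^2$, $\rho>0$, define
\begin{gather*}
Z^\pm=\big((0,\pm1),\,(0,\mp\tfrac{1+q}2),\,1\big),\qquad Z^0=\big(0,\,0,\,1-\sqrt{1+q}\big),\\
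Y=\big((-\rho,0),\,(\rho,0),\,-q\big).
\end{gather*}

\begin{lemma}\label{lem:chain}
For small $c$, the hexagon $(Z^-,Y,Z^+,SZ^+,SY,SZ^-)$ and the quadrilateral $(Z^-,Y,Z^+,Z^0)$ are strict null polygons.
\end{lemma}
\begin{proof}
The projections are simple. A direct computation gives
\begin{gather*}
Q(Z^\pm)=Q(Y)=\langle Y,GY\rangle=-q,\qquad \langle Z^\pm,GZ^\pm\rangle=-q-\tfrac12c^2,\\
\langle Y,G^jZ^\pm\rangle=-q(1\pm jc).
\end{gather*}
Hence $Q(Z^\pm-SZ^\pm)=Q(Y-Z^\pm)=0$, and also $Q(Z^\pm-Z^0)=0$. For the diagonals,
\[
Q(Y-SY)=-\tfrac q4,\qquad Q(Y-SZ^\pm)=Q(SY-Z^\mp)=-q(\tfrac14\mp c),
\]
and $Q(Y-Z^0)=-q+O(q^2)$. Finally, $Q(Z^+-Z^-)\to-4$ and $Q(Z^\pm-SZ^\mp)\to-2$ as $c\to0$.
\end{proof}

The \emph{chain} of length $n$ consists of the images of the hexagon under $S^0,\dots,S^{n-1}$ and of the quadrilateral under $S^n$. On the left it is bounded by $Z^-YZ^+$. On the right it is bounded by the path
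\[
Z^-,\ SZ^-,\ \dots,\ S^nZ^-,\ S^nZ^0,\ S^nZ^+,\ \dots,\ SZ^+,\ Z^+
\]
in $\{x_1=u_1=0\}$, which we call its \emph{trace}. The slope of $w$ on the trace is $\pm1+(k-1)c$ between $S^kZ^\pm$ and $S^{k+1}Z^\pm$, and it is $\pm\sqrt{1+q}+nc$ on the two middle sides.

Given an arch of the mirrored grid with sign $+$, there is a symmetry with $A$ a dilation, $\alpha>0$, $p_1=0$ and $\omega=0$ that takes $Z^\pm$ to its endpoints. As $c\to0$, the image of $Z^-YZ^+$ tends to the V-path. We fix $c$ so small that the mirror image of $\Pi_0$ remains strict when its V-path is replaced by this image, or by the reflection of this image in the $x_2$-direction.

\subsection*{Gluing}
A \emph{model configuration} is obtained from the grid by any of the following operations.
\begin{itemize}
\item[(a)] Along a row of arches, replace the coarser part of the grid by the mirror image of the finer part.
\item[(b)] Along the line $x_2=0$, switch from one sign to the other, or continue by the cylinder over the zigzags in the $x_2$-direction.
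\item[(c)] Stop the mirrored grid with sign $+$ at a row of arches and discard the finer part. Replace some arches of this row, at most one for each cell, by chains or reflected chains. Continue by the cylinder in the $x_1$-direction over the resulting path of arches and traces.
\end{itemize}
It consists of \emph{cells}, which are strict null polygons with an even number of corners, and of planar \emph{faces} of cylinders. A \emph{local model} is a cell together with all cells and faces that touch it. Up to symmetries with $\alpha>0$, there are only finitely many local models.

By a \emph{pattern} we mean a locally finite family of null polygons (cells) and planar null faces that fit together along their sides and whose projections tile an open set. We require that each face lies between two parallel segments or between two diverging rays, and that these end at corners of cells. The pattern is \emph{$\e$-standard} if for each cell there is a symmetry $T$ such that $T^{-1}$ takes the cell and everything touching it to within $\e$ of a local model. Here we compare the corners of cells and the planes of faces.

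Let $\K_M$ be the compact set of origami cones over $\R^2$ with a vertex at $0\in\V$ such that $|DX|\leq M$, the angles between creases are at least $1/M$, and $|[Dw]|\geq1/M$ on each crease.

\begin{defi}\label{def:regular}
An origami, all of whose creases end in at least one vertex, is \emph{$M$-regular} if there are a symmetry $T_v$ for each vertex $v$ and a number $b_e>0$ for each crease $e$ with the following properties.
\begin{itemize}
\item[(i)] Over $B_1$, $T_v^{-1}X$ agrees with an element of $\K_M$. The ellipses $B_v$ that correspond to $B_1$ under $T_v$ have disjoint closures.
\item[(ii)] If $e$ ends at $v$, then $T_v^{-1}$ takes the strip of half-width $b_e$ along $e$ to a strip with half-width in $[1/M,1]$.
\item[(iii)] Outside the ellipses at its ends, each strip meets no other strip and no other ellipse.
\end{itemize}
We write $\W=\sum_vW(T_v)$ and $\LL=\sum_e|[Dw]_e|^2|e|/b_e$, where $|e|$ is the length of the projection of $e$.
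\end{defi}

\begin{lemma}\label{lem:glue}
There are universal constants $\e_0,M_0$ such that the cells of every $\e_0$-standard pattern can be filled so as to give an $M_0$-regular origami. Each cell contains at most $M_0$ vertices, and each $T_v$ has the same amplitude and weight as the symmetry of a cell containing $v$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:fill} to the finitely many model cells. Choose $K$ so large that in every local model, the two inner normal derivatives of $w$ along each side of a cell have a positive sum. Then all sides of cells are creases, and all corners are vertices. Adjacent faces in a local model are not coplanar. For small $\e_0$, we fill each cell of the pattern with the image under $T$ of the filling given by Lemma \ref{lem:fill}. After normalization, the origami around each cell is a small perturbation of one of finitely many fixed ones, with the same graph of creases. So the gradients are bounded, and the jumps, the angles and the distances between disjoint creases are bounded from below, all by universal constants.

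Let $T_v$ be the symmetry of a cell containing $v$, composed with a translation and a small fixed dilation of $\V$. Let $b_e$ correspond to a much smaller fixed width in the normalization at one end of $e$. This gives (i)--(iii) around each cell. The normalized width of a face is comparable to $1$ at each of its ends. Since the creases bounding it are parallel or diverge, (ii) and (iii) hold along the faces as well.
\end{proof}

\section{Smoothing of origami and proof of Theorem \ref{thm:clamped}}
\label{sec:smooth}

We fix an even function $\phi\in C^2(\R)$ with $\phi(s)=|s|$ for $|s|\geq1$ and $\int_0^1\phi'^2=1$. We require that $\phi''>0$ for $|s|<\frac12$ and $\phi''<0$ for $\frac12<|s|<1$. We also require that $|\phi''(s)|=1/\big|\log|s-s_0|\big|$ for $s\in(-1,1)$ near each of the points $s_0=\pm\frac12,\pm1$. Such a function exists, since the remaining conditions define a convex set on which $\int_0^1\phi'^2$ takes values both below and above $1$. Because $\phi''$ vanishes so slowly,
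\begin{equation}\label{eq:slow}
\frac1{|I|}\int_I\frac{|\phi''|}{\max_I|\phi''|}\dd s\to1\qquad\text{uniformly for intervals }I\subset[-1,1]\text{ with }|I|\to0 .
\end{equation}

Up to a symmetry, an origami has the form $w=|x_2|$, $u=(0,-x_2/2)$ near a crease. To \emph{round} the crease with half-width $b$ means to replace this by $w=b\phi(x_2/b)$ and $u=(0,-\frac12\int_0^{x_2}(\partial_2w)^2)$. The result is a null sheet, and nothing changes for $|x_2|\geq b$.

Let $V\in\K_M$ and let $\sigma$ be small. We write $V^\cyl$ for a sheet obtained by rounding the creases of $V$ with half-widths in $[\sigma/M,\sigma]$. It is defined for $|x|\geq C\sigma$. Until the end of the proof of Proposition \ref{prop:core}, $C$ denotes constants that depend only on $M$.

\begin{lemma}\label{lem:ring}
Given $M$ and $\eta\in(0,1]$, the following holds for all small $\sigma$, all $V\in\K_M$ and all choices of $V^\cyl$. There is a null cone $V^\fan$ with apex $0$, of class $C^2$ away from the apex, with $|DV^\fan|\leq C$ and $|D^2V^\fan|\leq C/(\sigma|x|)$. It agrees with $V$ outside sectors of opening $C\sigma$ around the creases.

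Moreover, let $X^-,X^+$ be the sheets $V^\fan,V^\cyl$, in either order. Then there are a Lipschitz annulus $\mathcal A\subset B_{3/4}\setminus B_{1/C}$ around $0$ and a null sheet $X$ with $|DX|\leq C$ such that:
\begin{itemize}
\item[(i)] $X=X^+$ in the exterior of $\mathcal A$, and $X$ is a translate of $X^-$ in the $w$-direction in the region enclosed by $\mathcal A$.
\item[(ii)] Over $\mathcal A$, $X$ is an $M_0$-regular origami with $\W\leq\eta$ and $a(T_v)\leq\eta$. The sum $\LL$ is bounded in terms of $M,\eta,\sigma$.
\item[(iii)] As one approaches $\partial\mathcal A$, both $a(T_v)$ and $DX-DX^\pm$ tend to zero uniformly.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:chords}(ii) and compactness, we may assume that $V$ satisfies $2|x|\leq w\leq C|x|$. This is achieved by a symmetry with $A=\id$ that is bounded by $C$, together with its inverse. Near a crease $e$ we use linear coordinates, again with bounds $C$, in which $w=x_1\pm|x_2|$. Then $V^\cyl$ has $w=x_1+\psi(x_2)$, where $\psi=\pm\sigma_e\phi(\cdot/\sigma_e)$ and $\sigma/C\leq\sigma_e\leq C\sigma$. We define $V^\fan$ by replacing the cylinder over $\psi$ by the cone \eqref{eq:cone} over $\psi$, so that $w=x_1+x_1\psi(x_2/x_1)$. It has the stated properties. The rulings of both sheets are labeled by $s\in[-\sigma_e,\sigma_e]$, and
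\begin{equation}\label{eq:mismatch}
|V^\fan-V^\cyl|\leq C\sigma^2\qquad\text{where }|x_1-1|+|x_2|\leq C\sigma .
\end{equation}

\emph{The nodes.} Let $N$ be large and set
\[
d=\sigma/N,\qquad\alpha=\sigma/N^2,\qquad\zeta=\mu\alpha^2/d .
\]
Consider the measure $|\psi''|^{1/2}\mathrm ds$. Divide each of the three intervals on which $\psi''\neq0$ into parts of equal measure $(1+O(1/N))\sqrt\alpha$. Bisecting these $k$ times with respect to the measure gives the intervals of level $k$. Such an interval has length $l\geq2^{-k}d/C$. By \eqref{eq:slow}, its neighbors have length $(1+o(1))l$, and on these intervals $4^kl^2|\psi''|/\alpha$ tends to $1$ in the mean. Here $N\to\infty$, and the convergence is uniform in $k$ and $\sigma$.

Let $\mathbf e=(0,0,1)\in\V$, and let $w^\pm$ be the last component of $X^\pm$. On each ruling whose label is an endpoint of an interval of level $k$, we place the nodes
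\begin{align*}
&X^++8^{-k}\zeta\mathbf e&&\text{at the point where }w^+=1+d(1-2^{-k}),\quad k\geq0,\\
&X^-+(2-8^{-k})\zeta\mathbf e&&\text{at the point where }w^-=1-d(1-2^{-k}),\quad k\geq1 .
\end{align*}
They accumulate on the curves $\{w^\pm=1\pm d\}$, which bound $\mathcal A$. We set $X=X^+$ in the exterior of $\mathcal A$, and $X=X^-+2\zeta\mathbf e$ in the enclosed region.

\emph{Comparison with the grid.} Consider the nodes around an interval of level $k$, with length $l$ and endpoint $s_0$. Let $p=Dw^\pm$ on the ruling $s_0$. Move the tangent plane along this ruling to $\{u=0,w=0\}$ by a symmetry with $A=\id$ and $\alpha=1$. This turns $\mathbf e$ into $(0,p,1)$. Use the coordinates $t=p\cdot x$ and $\tilde s=x_2-s_0$ for the cylinder, or $\tilde s=x_2-s_0x_1$ for the cone. Rescale by the symmetry that divides $t,\tilde s,w$ by $2^{-k}d,\ l,\ 4^{-k}\alpha$. It divides the $t$-component of $u$ by $8^{-k}\zeta/\mu$.

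Up to a translation, the shifts along $\mathbf e$ now produce exactly the values of $u_1$ in the grid (for $X^-$) or in the mirrored grid (for $X^+$). Their effect on $w$ is $O(1/N)$. The level curves of $w^\pm$ deviate from lines $t=\text{const}$ by $O(1/N)$. The cross-section tends to $\pm\tilde s^2/2$ in $C^1$, with a change of sign where $\psi''$ changes sign. By \eqref{eq:cone}, the normalized cone differs from the cylinder over its cross-section by $O(\sigma)$. Finally, for fixed $N$, the mismatch \eqref{eq:mismatch} in the middle row is $O(\sigma)$ after normalization. So if first $N$ is chosen large and then $\sigma$ small, the normalized nodes are as close as we wish to those of a model configuration of type (a), (b). We join them by null paths close to arches and zigzags.

\emph{The flat sectors.} Between two creases, $V$ is linear. Normalize as above, with $t=w$. On both bounding rulings, the nodes of a given row then have the same values of $t$, of $w$ and of the $t$-component of $u$, and the other component of $u$ vanishes. We choose the zigzags between consecutive rows in these three variables, use the same ones on both sides, and fill the sector with the cylinder over them. Its creases are parallel.

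We have obtained an $\e_0$-standard pattern over $\mathcal A$, and we apply Lemma \ref{lem:glue}. A cell of level $k$ has amplitude at most $C2^{-k}/N$ and weight at most $C(2^{-k}/N)^2\,l/(2^{-k}d)$. The lengths $l$ in a row add up to at most $C\sigma$. Hence
\[
\W\leq C\sum_{k\geq0}\frac{2^{-k}}N\leq\frac CN,\qquad\LL\leq C\W+C\sum_{k\geq0}\frac{(2^{-k}/N)^2}{2^{-k}d}\leq\frac C{N\sigma},
\]
where the last sum accounts for the flat sectors. On level $k$ we have $|DX-DX^\pm|\leq C2^{-k}/N$, plus $C\sigma$ if $k=0$. This proves the lemma.
\end{proof}

A \emph{core} for $V^\cyl$ is a sheet in $W^{2,2}(B_1)$ that equals $V^\cyl$ near $\partial B_1$. Let $X$ be an $M$-regular origami with $|DX|\leq C$, $a(T_v)\leq1$ and $\diam B_v\leq2$. We \emph{smooth} it by rounding each crease with half-width $\sigma b_e$, and by inserting over each $B_v$ the image of a core under $T_v$. Suppose that the gradients of all these cores are bounded by $M'\geq1$, and their energies $\F_h$ by $F$. By \eqref{eq:scaling}, the resulting sheet $\tilde X\in W^{2,2}_{\rm loc}$ satisfies
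\begin{equation}\label{eq:insert}
\F_h(\tilde X)\leq C\big(F\,\W+\LL/\sigma\big).
\end{equation}
On $B_v$ and on the strips that end at $v$, we also have
\begin{equation}\label{eq:close}
|D\tilde X-DX|\leq CM'a(T_v),\qquad|\tilde X-X|\leq CM'a(T_v)\diam B_v .
\end{equation}

\begin{proposition}\label{prop:core}
Let $M\geq M_0$. There are $\sigma,M',C_1>0$ such that for all $h\leq\frac12$, all $V\in\K_M$ and all choices of $V^\cyl$, there is a core $X$ with $|DX|\leq M'$ and $\F_h(X;B_1)\leq C_1|\log h|$.
\end{proposition}
\begin{proof}
We choose $M'=2C_0$, with $C_0=C_0(M)$ as below, then a small $\eta$, and then $\sigma$ according to Lemma \ref{lem:ring}. Let $F(h)$ be the supremum, over all $V^\cyl$, of the infimum of $\F_h$ over cores with $|DX|\leq M'$. Multiplying the components $u,w$ of $V^\cyl$ by a fixed cutoff function gives a core with $|DX|\leq C_0$. So $F(h)$ is finite, and it suffices to consider small $h$.

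Apply Lemma \ref{lem:ring} with $X^-=V^\fan$ and $X^+=V^\cyl$, and cut off the tip of the cone on $B_h$. The gradient of the resulting sheet is bounded by $C_0$, independently of $\eta$ and $\sigma$. The origami over $\mathcal A$ is $M$-regular because $M\geq M_0$. We smooth it with cores of energy at most $F(h)+1$. By \eqref{eq:close} and Lemma \ref{lem:ring}(iii), the traces of the sheet and of its gradient match on $\partial\mathcal A$. So we obtain a core $\tilde X$ with
\[
|D\tilde X|\leq C_0+C\eta M',\qquad\F_h(\tilde X;B_1)\leq C(M,\eta,\sigma)|\log h|+C\eta\,(F(h)+1).
\]
Choose $\eta$ such that $C\eta\leq\frac12$. Then $\tilde X$ is admissible, and
\[
F(h)\leq C(M,\eta,\sigma)|\log h|+\tfrac12(F(h)+1).
\]
Since $F(h)$ is finite, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clamped}]
Fix $V\in\K_{M_0}$, and let $\sigma$ be given by Proposition \ref{prop:core} for $M=M_0$. For $\tau\ll\sigma$, round all creases of $V$ with half-width $\tau$. Apply Lemma \ref{lem:ring} with $\tau$ in place of $\sigma$, with $\eta=1$, and now with $X^+=V^\fan$ and $X^-=V^\cyl$. Smooth the origami over $\mathcal A$ by the cores of Proposition \ref{prop:core}. After a dilation by $\sigma/\tau$, the creases of $V^\cyl$ have half-width $\sigma$. So we can insert one more such core over $B_{\tau/\sigma}$, by a symmetry of weight $1$. We obtain sheets $X_h$ that equal $V^\fan$ outside $B_{3/4}$ and satisfy
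\[
|DX_h|\leq C,\qquad\F_h(X_h;B_2)\leq C|\log h|+C(\tau),
\]
where $C$ does not depend on $\tau$.

Replace $(u,w)$ by $(\alpha^2u,\alpha w)$, with a small $\alpha$ independent of $\tau$, and apply Lemma \ref{lem:transfer}. The cone $V^\fan$ becomes an isometric cone $y_\gamma$ with $\gamma\in C^2$. The sheets $X_h$ become deformations $y_h$ that equal $y_\gamma$ near $\partial B_1$ and obey the claimed energy bound. The normal of $y_\gamma$ changes by a fixed amount along an arc of length at most $C\tau$. Hence $\E(\gamma)\geq1/(C\tau)$, which exceeds $K$ for small $\tau$.
\end{proof}

\section{Construction of the competitor in Theorem \ref{thm:main}}
\label{sec:main}

Let $X^0$ be the cone \eqref{eq:cone} over $\psi=s^2/2$, that is,
\[
X^0=x_1\Big((1,s),\ \big(\tfrac1{24}s^4,-\tfrac16s^3\big),\ \tfrac12s^2\Big),\qquad s=x_2/x_1 .
\]
The next proposition says that a sector of $X^0$ of opening $\ell$ can be bent upwards by an angle of order $\ell^3$, at a cost $o(\ell^3)$.

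\begin{proposition}\label{prop:lift}
Let $J$ be a bounded open interval and let $0\leq\chi\in C_c^\infty(J)$. There is $C=C(J,\chi)$ such that for all small $\eta>0$ and all $\ell<\ell_0(\eta)$, there are sheets $X_h=(x,u_h,w_h)$, $h\leq\frac12$, over $\Sigma=\{x_1>0,\ x_2/x_1\in\ell J\}$ with the following properties.
\begin{itemize}
\item[(i)] $X_h=X^0$ for $x_1\leq\frac12$, and the extension of $X_h$ by $X^0$ is in $W^{2,2}_{\rm loc}(\{x_1>0\})$.
\item[(ii)] $|Du_h|+|Dw_h|\leq C\ell$, and $|u_{h,1}|+\ell|u_{h,2}|+\ell^2|w_h|\leq C\ell^4x_1$.
\item[(iii)] $\displaystyle w_h\geq\frac{x_2^2}{2x_1}+\ell^3\Big((x_1-1)\,\chi\Big(\frac{x_2}{\ell x_1}\Big)-C\eta x_1\Big)$.
\item[(iv)] For every $r>1$, $\displaystyle\limsup_{h\to0}|\log h|^{-1}\F_h\big(X_h;\Sigma\cap\{\tfrac12<x_1<r\}\big)\leq C\eta\ell^3$.
\end{itemize}
\end{proposition}

The idea is to shorten the rulings near $x_1=1$ by an amount $\Phi(s)\geq0$. This bends them upwards by the angle $\Phi''$, and the grid absorbs the excess length at a cost of order $\int\Phi^{1/3}\mathrm ds$. To keep $\Phi$ small although $\Phi''$ is of order $\ell^3$, we give it many concave kinks. Each kink emits a thin radial wrinkle, which is created by a pair of chains.

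\begin{proof}
In this proof, $C$ depends only on $J$ and $\chi$, and $o(\cdot)$ refers to $\ell\to0$ with $\eta$ fixed. We choose $L,\lambda,k_0$ such that
\[
L=\eta\ell^2,\qquad\lambda\in2L\Z,\quad\lambda=(1+o(1))\eta^2\ell^{3/2},\qquad\tfrac12\eta^2<2^{-k_0}\leq\eta^2,
\]
and we set $L'=2^{-k_0}L$. Let $s_i$ run through the points of $\lambda\Z$ with $\chi(s_i/\ell)>0$. By a \emph{spline} we mean a $C^3$ function that is piecewise polynomial of degree at most $4$, with finitely many knots.

\emph{Step 1: The cross-section.} Fix a spline $\Psi$ that is positive on $J$, zero outside $J$, and equal to $1$ on an open interval containing $\supp\chi$. Near each end of $J$ it is a multiple of the fourth power of the distance to that end. Let $l(s)=L\Psi(s/\ell)^{1/3}$, so that $|l'|\leq CL/\ell$. We divide $\ell J$ into intervals of length $(1+o(1))l(s)$, which accumulate at its two ends. We arrange that the interior knots of $\Psi(\cdot/\ell)$ are division points, and that the division points coincide with $L\Z$ within distance $2\lambda$ of the points $s_i$. Bisecting $k$ times gives the intervals of level $k$. The endpoints of the intervals of level $k_0$ will be called \emph{mesh points}.

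We define a path $(s,u_2(s),\psi(s))$ with $u_2'=-\frac12\psi'^2$ that agrees with $(s,-s^3/6,s^2/2)$ at the mesh points. Over $[s_i,s_i+L']$ we take the trace of a chain of length $n$, and over $[s_i-L',s_i]$ its reflection. Then $\psi'-s_i$ is odd with respect to $s_i$ on these two intervals. Over all other intervals of level $k_0$ we take arches. Let $p_*$ be the value of $\psi'-s_i$ just to the left of the middle corner $s_i+L'/2$. It does not depend on $i$, and it grows by a fixed multiple of $L'$ when $n$ increases by one. With a large constant $C_*=C_*(\chi)$ to be fixed in Step 2, we choose $n$ such that
\begin{equation}\label{eq:n}
p_*=(1+o(1))C_*\ell^{3/2},\qquad n\leq C\ell^{3/2}/L' .
\end{equation}
Everywhere we have $|\psi-s^2/2|\leq Cl^2$.

\emph{Step 2: The shortening.} Let $K_1,K_3$ be even functions supported in $[-\frac32,\frac32]$ such that $K_1+\frac12|t|$ and $K_3+\frac16|t|^3$ are splines with knots $\pm\frac12,\pm\frac32$. Explicitly, $(K_1+\frac12|t|)''$ is the threefold convolution of the characteristic function of $[-\frac12,\frac12]$, and $(K_3+\frac16|t|^3)''''$ is the even step function with these knots that has integral $2$ and second moment $0$. We set
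\[
\vartheta_i=\frac{\lambda\ell^3\chi(s_i/\ell)}{p_*^2},\qquad\Phi(s)=l(s)^3+\sum_i\vartheta_i\,\big(p_*^2\lambda K_1+\lambda^3K_3\big)\Big(\frac{s-s_i}\lambda\Big).
\]
In what follows, derivatives of $\Phi$ are taken away from the points $s_i$.

The terms with $K_1$ contribute to $\Phi''$ the quadratic B-spline series with coefficients $\ell^3\chi(s_i/\ell)$. This series equals $\ell^3\chi(s/\ell)+O(\ell^2\lambda)$. Its first and second derivatives are bounded by the difference quotients of the coefficients, hence by $C\ell^2$ and $C\ell$. For the terms with $K_3$ we use $0\leq\vartheta_i\leq2\lambda\max\chi/C_*^2$. If $C_*$ is large, we obtain
\begin{equation}\label{eq:Phi}
|\Phi'|\leq C\ell^3\lambda,\qquad|\Phi''-\ell^3\chi(s/\ell)|\leq C\lambda^2,\qquad|\Phi'''|\leq C\lambda,\qquad|\Phi''''|\leq\tfrac12 .
\end{equation}
The sum in the definition of $\Phi$ is supported where $l=L$, and it is bounded by $C\ell^3\lambda^2\leq C\eta L^3$. Near the ends of $\ell J$ we have $|\Phi^{(j)}|\leq C(L/\ell)^jl^{3-j}$ for $j\leq3$. Thus, uniformly on $\ell J$,
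\begin{equation}\label{eq:Phislow}
\tfrac12l^3\leq\Phi\leq2l^3,\qquad\Phi^{(j)}=o(l^{3-j})\quad\text{for }j=1,2,3 .
\end{equation}

\emph{Step 3: The origami for $x_1\geq1$.} Call a pair $(u_1,g)$ of functions on $\ell J$ an \emph{extension} if $u_1$ is continuous, $u_1'$ and $g$ are constant between the corners of $\psi$, and
\[
[u_1']=-\bar g\,[\psi']\qquad\text{at each corner.}
\]
The extensions form a vector space. To each side of the path $((1,s),(u_1,u_2),\psi)$ we attach the null plane with $\partial_1w=g$. On this plane, $\partial_1u_1=-\frac12g^2$ and $\partial_1u_2=-g\psi'-u_1'$. By the jump condition and the identity $[g\psi']=\bar g[\psi']+\overline{\psi'}[g]$, neighboring planes meet over the ray from $(1,s)$ in the direction $(1,v)$, where $v=-[g]/[\psi']$. If $v$ increases from corner to corner, they form an origami with diverging creases.

The following pairs are extensions:
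\[
\begin{array}{c|c|c|c|c}
u_1&g&v&u_1\text{ at mesh points}&g+v(\psi'-s)\\\hline
1,\ s&0&0&1,\ s&0\\
\psi&-1&0&s^2/2&-1\\
-u_2&-\psi'&1&s^3/6&-s\\
-su_2-\psi^2/2&\psi-s\psi'&s&s^4/24&\psi-s^2
\end{array}
\]
By linearity, each polynomial $\pi$ of degree at most $4$ defines an extension, its \emph{lift}. For a mesh point $s_0$, the lift of $(s-s_0)^4$ vanishes on the two sides adjacent to $s_0$. So every spline $\pi$ whose knots in $\ell J$ are mesh points has a lift as well. It satisfies $u_1=\pi$ at the mesh points, and at the corners
\begin{equation}\label{eq:lift}
v=\pi''',\qquad g+v(\psi'-s)=-\pi''+\pi''''(\psi-s^2/2).
\end{equation}

We need one more extension for each $i$, the \emph{wrinkle}. With $\tilde s=s-s_i$ and $\tilde p=\psi'-s_i$, it is given by
\[
(u_1',\,g)=\begin{cases}(p_*\tilde p,\ -p_*)&\text{if }|\tilde s|<L'/2,\\[2pt] \sgn(\tilde s)\,\big(\tfrac12(p_*^2+\tilde p^2),\ -\tilde p\big)&\text{if }|\tilde s|>L'/2.\end{cases}
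\]
Both formulas satisfy the jump condition, and they agree on the sides just inside $\tilde s=\pm L'/2$. So the wrinkle is an extension. At corners with $|\tilde s|\geq L'/2$ it has $v=\sgn\tilde s$ and $g+v(\psi'-s)=-|\tilde s|$. At the other corners it has $v=0$ and $g=-p_*$. Since $u_1'$ is odd for $|\tilde s|<L'$, we can choose the constant of integration such that $u_1=\frac12p_*^2|\tilde s|+\frac16|\tilde s|^3$ at all mesh points other than $s_i$.

By the choice of $K_1$ and $K_3$,
\[
\pi=\tfrac1{24}s^4-\Phi-\sum_i\vartheta_i\big(\tfrac12p_*^2|s-s_i|+\tfrac16|s-s_i|^3\big)
\]
is a spline whose knots in $\ell J$ are mesh points. We take its lift, and we add $\vartheta_i$ times the $i$-th wrinkle for each $i$. Then $u_1=s^4/24-\Phi$ at all mesh points other than the $s_i$. The slopes $v$ are increasing, because $\pi''''\geq\frac12$ and $\vartheta_i\geq0$. Also $|v-s|\leq C\lambda$. So we obtain an origami $X$ over $\Sigma\cap\{x_1\geq1\}$. Towards the two rays that bound $\Sigma$, both $X-X^0$ and its gradient tend to zero. We have $|v|,|\psi'|\leq C\ell$, $|g|\leq C\ell^2$ and $|u_1'|\leq C\ell^3$. Integration along the creases shows that $X$ satisfies (ii).

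On the crease that starts at $(1,s)$, write $x_1=1+t$. Then $x_2=s+tv$, $w=\psi+t(g+v\psi')$, and
\[
w-\frac{x_2^2}{2x_1}=\psi-\frac{s^2}2+t\Big(g+v(\psi'-s)+\frac{s^2}2\Big)-\frac{t^2(v-s)^2}{2(1+t)} .
\]
By \eqref{eq:lift} and the formulas for the wrinkles, the bracket equals $\Phi''+O(L^2+\lambda p_*)$. Since $L^2+\lambda^2+\lambda p_*\leq C\eta\ell^3$, \eqref{eq:Phi} gives (iii) on the creases. Between two creases, the left hand side is concave in $x_2$, and $\chi(x_2/(\ell x_1))$ varies by $o(1)$. So $X$ satisfies (iii) for all $x_1\geq1$.

\emph{Step 4: Joining $X^0$ to the origami.} Let $\Phi_1=\Phi/(2-8^{-k_0})$ and $d=\mu l^4/\Phi_1$. By \eqref{eq:Phislow}, $d$ is comparable to $l$, and $d'=o(1)$. For each endpoint $s$ of an interval of level $k$, we obtain nodes by taking points of $X^0$ over the ray $x_2=sx_1$ and lowering their component $u_1$:
\begin{align*}
&\text{by }8^{-k}\Phi_1(s)&&\text{at }x_1=1-d(s)(2-2^{-k}-2^{-k_0}),\quad k\geq0,\\
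&\text{by }(2-8^{-k})\Phi_1(s)&&\text{at }x_1=1-d(s)(2^{-k}-2^{-k_0}),\quad0\leq k<k_0 .
\end{align*}
The two rules agree for $k=0$. The last row, which corresponds to $k=k_0$ in the second rule, is the boundary of the origami from Step 3. To the left of the curve on which the nodes of the first kind accumulate, we set $X=X^0$.

To compare with the models near a point $s_0$, we apply the symmetry of $X^0$ that shifts $s$ by $-s_0$. It preserves the form of the construction, so we may assume $s_0=0$. On level $k$ we divide $x_1,x_2,w$ by $2^{-k}d,\ 2^{-k}l,\ 4^{-k}l^2$, and hence $u_1$ by $8^{-k}\Phi_1/\mu$. By \eqref{eq:Phislow}, and since $k_0$ is fixed, the normalized nodes are within $o(1)$ of those of a model configuration of type (a), (c), up to a translation. We join them by null paths close to arches and zigzags.

On the arches of the last row, the table in Step 3 and \eqref{eq:Phislow} give $u_1'=o(l^2)$ and $g=o(l)$. On the chains, where $|\psi'|\leq Cp_*$, we get from \eqref{eq:Phi} that
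\[
|u_1'|\leq C\ell^{9/2}=o(L^2),\qquad|g|\leq C\ell^3=o(L).
\]
We place the interior corners $S^jY$ of a chain as in the model, measuring $u_1$ from its value at the middle of the trace. The map $S^{-j}$ multiplies $x$ and $u_1$ by the same factor, and it does not change $u_1'$ or $g$. So all cells of the chain, and the faces next to them, are within $o(1)$ of their models, uniformly in $j$.

For small $\ell$ the pattern is therefore $\e_0$-standard, and Lemma \ref{lem:glue} completes $X$ to an $M_0$-regular origami. On a cell of level $k$ we have $|DX-DX^0|\leq C2^{-k}l$, and on the chains $|DX-DX^0|\leq Cp_*$. On all cells, $|X-X^0|\leq CL^2$.

\emph{Step 5: The energy.} A cell of level $k$ has weight at most $C(2^{-k}l)^2$, and a cell of a chain has weight at most $CL'^2$. There are at most $C\ell/\lambda$ chains. By \eqref{eq:n},
\[
\W\leq C\sum_{k\geq0}2^{-k}\int_{\ell J}l\dd s+C\,\frac\ell\lambda\,nL'^2\leq C\ell L+C\ell\,\frac{\ell^{3/2}L'}\lambda\leq C\ell L=C\eta\ell^3 .
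\]
Over $\{x_1<r\}$, the creases that start on an arch of the last row contribute at most $Crl$ to $\LL$, and only finitely many creases start on the traces of chains. So $\LL$ is finite there. Let $X_h$ be the smoothing of $X$ by the cores of Proposition \ref{prop:core} for $M=M_0$. Then (iv) follows from \eqref{eq:insert}. By \eqref{eq:close}, the smoothing changes $X$ by at most $CL^2\leq C\ell^4$ and $DX$ by at most $CL$. Thus (ii) and (iii) persist. Both changes tend to zero at the interface with $X^0$, which gives (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: Coordinates.} Rotate $\R^3$ so that $\gamma(0)=e_1$, $\gamma'(0)=e_2$, and the axis of the cylinder is $\mathbf a=(\delta,0,\sqrt{1-\delta^2})$. We describe spherical curves near $e_1$ by functions $f$, as the radial projections of $s\mapsto(1,s,f(s))$. The length element and the ratio $\kappa/f''$ are smooth functions of $(s,f,f')$, both of the form $1+O(s^2+f^2+f'^2)$. The rim is given by $f_\rim=\frac12\kappa_0s^2+O(s^4)$. The minimizer is given by $f_\gamma=f_\rim+H$, where $H\geq0$, $H=0$ for $s\leq0$, and
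\[
H''=ms_++O(s^2).
\]
By Lemma \ref{lem:force}, $m>0$.

\emph{Step 2: A cheaper cone that violates the constraint.} Fix $\varrho\in C_c^\infty((-3,3);[0,1])$ with $\varrho=1$ on $[-2,2]$. For $\beta\in(0,1)$, let
\[
P(t)=\beta^{3/2}(t+1)(t-\beta),\qquad\Theta(t)=\varrho(t)P(t)-\tfrac m6\,\varrho(t/\beta)\,t_+^3 .
\]
Then $\Theta(0)=-\beta^{5/2}$ and $\int\Theta''^2\leq C\beta^3$. We fix $\beta$ so small that
\[
c_0:=-2m\Theta(0)-\int\Theta''^2>0 .
\]
Write $\frac12\kappa_0s^2+\ell^3P(s/\ell)=\frac12\kappa_1s^2+p_2s+p_1$. Then $\kappa_1=\kappa_0+O(\ell)$, $p_2=O(\ell^2)$ and $p_1=O(\ell^3)$. Let $T$ be the linear symmetry with $A=\frac12\id$, $\alpha=\frac12\kappa_1$, $p=(p_1,p_2)$ and $\omega=0$. Lemma \ref{lem:transfer} turns $TX^0$, restricted to $|x_2|<4\ell x_1$, into an isometric cone. On the line $x_1=1$, the functions $\ell^{-4}u_1$, $\ell^{-3}u_2$ and $\ell^{-2}w$ are polynomials in $x_2/\ell$ with bounded coefficients. So this cone is given by a function
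\[
f^\ell=f_\rim+\ell^3P(s/\ell)+O_2(\ell^4)\qquad\text{on }[-3\ell,3\ell].
\]
Here $O_2(\ell^4)$ stands for a term whose $j$-th derivative is $O(\ell^{4-j})$ for $j\leq2$. We replace $f_\gamma$ by
\[
f=f_\rim+\big(1-\varrho(s/(\beta\ell))\big)H+\varrho(s/\ell)(f^\ell-f_\rim).
\]
Then $f=f^\ell$ on $[-2\ell,2\beta\ell]$. For small $\ell$ we have $f\geq f_\rim$ outside $[-\frac54\ell,\frac54\beta\ell]$, because $P>0$ outside $[-1,\beta]$. The difference $f-f_\gamma=\ell^3\Theta(s/\ell)+O_2(\ell^4)$ is supported in $[-3\ell,3\ell]$. Hence the length of the curve changes by $O(\ell^4)$, and its energy changes by
\[
2\int(\kappa_0+ms_+)(f-f_\gamma)''\dd s+\int\big((f-f_\gamma)''\big)^2\dd s+O(\ell^4)=-c_0\ell^3+O(\ell^4).
\]
We restore the length by a normal variation of size $O(\ell^4)$, supported in a fixed compact arc on which $\gamma\cdot\mathbf a>\delta$ and $\kappa\neq0$. This gives a closed unit speed curve $\tilde\gamma$ with
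\begin{equation}\label{eq:gain}
\E(\tilde\gamma)=E_\delta-c_0\ell^3+O(\ell^4).
\end{equation}
We choose its parameter so that $y_{\tilde\gamma}$ extends the part of the isometric cone above on which $f=f^\ell$. Then $\tilde\gamma\to\gamma$ in $C^1$ as $\ell\to0$.

\emph{Step 3: Lifting the cone above the rim.} Let $J=(-\frac32,\frac32\beta)$, and choose $0\leq\chi\in C_c^\infty(J)$ such that $P+\frac14\kappa_0\chi>0$ on $\bar J$. Let $X_h$ be given by Proposition \ref{prop:lift}, and apply Lemma \ref{lem:transfer} to $TX_h=(x,u,w)$ over $\Sigma$. The map $\xi$ agrees with the one for $TX^0$ on $\partial\Sigma$, so both have the same image. On the sector $\xi(\Sigma)$ we let $y_h$ be the resulting deformation, and elsewhere we set $y_h=y_{\tilde\gamma}$. Finally we cut off the tip on $B_h$. By parts (i) and (ii) of the proposition, $y_h\in W^{2,2}(B_R;\R^3)$, and $|Dy_h-Dy_\gamma|\leq\e$ outside $B_h$ if $\ell$ is small.

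We check the constraints. The solid cone $\{z\cdot\mathbf a\geq\delta|z|\}$ does not meet the obstacle. Outside $\xi(\Sigma)$ we have $\tilde\gamma\cdot\mathbf a\geq\delta$, so the constraints hold there. Now let $x\in\Sigma$, and write $y=y_h(\xi(x))$. If $x_1\leq\frac34$, then $y$ lies within $C\ell$ of the segment $[0,\frac34e_1]$, which has positive distance from the obstacle, and $\xi(x)\notin\partial B_R$. If $x_1\geq\frac34$, then $x_1-\frac12\geq\frac13x_1$, and part (iii) gives
\[
w\geq\kappa_0\frac{x_2^2}{2x_1}+\ell^3x_1\Big(\big(P+\tfrac13\kappa_1\chi\big)\Big(\frac{x_2}{\ell x_1}\Big)-C\eta\Big)\geq\kappa_0\frac{x_2^2}{2x_1}+\frac{\ell^3x_1}C
\]
for small $\eta$ and $\ell$. By part (ii), both $|y|$ and $|\xi|$ equal $x_1+x_2^2/(2x_1)+O(\ell^4x_1)$, while
\[
y\cdot\mathbf a=\delta x_1+\sqrt{1-\delta^2}\,w+O(\ell^4x_1).
\]
Since $\sqrt{1-\delta^2}\,\kappa_0=\delta$, it follows that $y\cdot\mathbf a\geq\delta\max(|y|,|\xi|)$ for small $\ell$. Hence $y_h\in\mathcal Y_\delta$.

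By \eqref{eq:gain}, part (iv) of the proposition and Lemma \ref{lem:transfer},
\[
\limsup_{h\to0}\frac{I_h(y_h)}{h^2|\log h|}\leq E_\delta-c_0\ell^3+C\eta\ell^3+O(\ell^4),
\]
where $C$ depends neither on $\eta$ nor on $\ell$. We choose first $\eta$ and then $\ell$ so small that the right hand side is less than $E_\delta$.
\end{proof}

\end{document}
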